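\documentclass[11pt]{report}
\usepackage{amsmath,amssymb}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\A{{\mathbb A}}
\newcommand\G{{\mathbb G}}
\newcommand\cF{{\cal F}}
\newcommand\cO{{\cal O}}
\newcommand\cN{{\cal N}}
\newcommand\cD{{\cal D}}
\newcommand\ft{{\mathfrak t}}
\newcommand\eps{\varepsilon}
\newcommand\lto{\longrightarrow}
\newcommand\wt{\widetilde}
\newcommand\Mloc{{\rm\bf M}}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\adj{adj}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\im{im}
\newcommand\qed{\hfill$\square$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{stz}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}

\begin{document}

\title{\bf On regular and semi-stable models of certain Shimura varieties of level $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
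\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\chapter{Introduction}

For arithmetic applications one would like a Shimura variety to have a
regular integral model, and a semi-stable one after a finite extension
of the base field. At parahoric level this is a question about the local
models of Rapoport and Zink \cite{RZ}. G\"ortz \cite{G} proved that
these are flat for unramified data of (EL) type, and resolutions are
now known in a number of cases; see \cite{YZZ} and the references there.

Much less is known at deeper level. Drinfeld level structures give
regular models of modular curves (Katz and Mazur \cite{KM}) and of the
varieties of Harris and Taylor \cite{HT}. But they require a
$p$-divisible group of dimension one, and their direct generalization
is not even flat (Chai and Norman \cite{CN}). In higher dimension, most
work concerns the tame coverings of level $\Gamma_1(p)$, see Pappas
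\cite{P}, Marazza \cite{Ma}, and Pappas and Rapoport \cite{PR}. For
other levels of depth zero see Takaya \cite{Ta}.

In this article we treat the levels $\Gamma_0(p^2)$ and
$\Gamma_1(p^2)$ for the data considered in \cite{G}, in every rank and
signature and for every prime $p$.

Let $k$ be an algebraically closed field of characteristic $p$, and
$W=W(k)$. Let $F$ be a finite product of finite unramified extensions
of $\Q_p$. Let $S$ be a smooth $W$-scheme of finite type and of relative
dimension $N$. Let $X$ be a $p$-divisible group over $S$ with an action
of $O_F$, whose Tate module on the generic fibre is free of rank
$n\ge2$ over $O_F$. We assume that $X$ is {\em versal}: for all
$s\in S(k)$, the formal completion of $S$ at $s$ is formally smooth
over the deformation space of $X_s$ with its $O_F$-action.

By the theorem of Serre and Tate, examples are given by the Hilbert
modular varieties at unramified primes \cite{Rap}, and by the smooth
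models of unitary Shimura varieties of PEL-type \cite{Ko}. In the latter
case $F$ is a product of completions of the totally real field at
places which split in the CM field, and the signatures are arbitrary.

Denote by $S_0(p^2)$ the finite \'etale covering of the generic fibre
of $S$ which parametrizes the submodules of $X[p^2]$ that are free of
rank one over $O_F/p^2$. Denote by $S_1(p^2)$ the covering which
parametrizes such a submodule together with a generator. In the
examples these are the Shimura varieties of level $\Gamma_0(p^2)$ and
$\Gamma_1(p^2)$. By a {\em model} we always mean a flat model which is
projective over $S$.

\medskip
{\bf Main Theorem.} {\em
i) $S_0(p^2)$ has a log smooth model $Y_0$ over $W$. There is a diagram
$Y_0\longleftarrow \wt Y_0\lto\Mloc$, where the first arrow is a torsor
under a torus, the second one is smooth, and $\Mloc$ is an explicit
toric scheme which depends only on $F$.

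ii) If $F=\Q_p\times\cdots\times\Q_p$, then $S_1(p^2)$ has a log smooth
model over $W[\zeta_{p^2}]$.

iii) In both cases there is a semi-stable model over a finite extension
of $W$.

iv) $S_0(p^2)$ has a regular model over $W$. If $F=\Q_p$, then so has
$S_1(p^2)$.}
\medskip

For modular curves, iv) is contained in \cite{KM}, and the stable
reduction of $X_0(p^2)$ was determined by Edixhoven \cite{E}. Note that
$\Gamma_1(p^2)$ is a level of positive depth: it does not contain the
pro-$p$ radical of any parahoric subgroup, and the covering
$S_1(p^2)\to S_0(p^2)$ is wildly ramified.

For $F=\Q_p$ we obtain a more precise result (theorem \ref{regular}).
The flat closure of $S_0(p^2)$ in the scheme of chains of two
$p$-isogenies is already regular, and at its worst points it is
described, up to smooth morphisms, by the single equation
$$ ab'\,(b'x+ay)^{p-1}=p. $$
For elliptic curves $x$ and $y$ are units, and one recovers the three
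branches of $X_0(p^2)$ through a supersingular point. In general they
are additional coordinates.

Here is an outline of the proof. A chain of two isogenies has two
kernels $H'$ and $H$, which are Raynaud schemes. They are described by
parameters $a'_\tau,b'_\tau$ and $a_\tau,b_\tau$, where $\tau$ runs
through the homomorphisms $O_F\to W$. Multiplication by $p$ gives a
homomorphism $H\to H'$ with parameters $e_\tau$. The relations between
these functions that come from Raynaud's theory are binomial, so we
obtain a morphism to a toric scheme. It is not smooth: the tangent
spaces of its fibres are too large by one for each $\tau$ with
$b_\tau=a'_\tau=0$. The main point is that there is a further relation
$$ e_\tau=b'_\tau x_\tau+a_\tau y_\tau . $$
After blowing up the ideal $(a_\tau,b'_\tau)$ we can divide this
relation by a generator of the ideal. A deformation argument of second
order shows that the divided relations remove exactly the superfluous
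tangent vectors. To pass to $\Gamma_1(p^2)$ we show that the wild part
of the covering has an equation $\Phi(v)=x/a$, where $\Phi$ is a
polynomial of degree $p$. Over $W[\zeta_{p^2}]$, Cartier duality gives a
second such equation, with right hand side $y/b'$. At each point of a
suitable blow-up, one of the two equations shows that the covering is
log smooth.

The use of Raynaud's parameters for such moduli problems goes back to
\cite{P}, and toric schemes are used as local models at level
$\Gamma_1(p)$ in \cite{PR}. Deducing regularity from a bound on the
tangent space is the method of \cite{KM}. The expectation that equations
involving Frobenius should have toroidal solutions comes from
Lafforgue's compactification of the Lang isogeny \cite{L}. Over a
discrete valuation ring, the models of $\Z/p^2\Z$ have been classified
by Tossici \cite{To}; we do not use this classification.

The theorem falls short of a solution of the general problem. I do not
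know how to treat the levels $p^m$ with $m\ge3$, the symplectic group,
or ramified $F$, nor how to remove the restriction on $F$ in ii).

\chapter{Raynaud Schemes and Toroidal Schemes}

Let $\Sigma=\Hom(O_F,W)$ and $d=\#\Sigma$. The Frobenius $\sigma$ of
$W$ permutes $\Sigma$, and we write $\tau^-=\sigma^{-1}\tau$. An
$O_F\otimes W$-module $M$ decomposes as $\bigoplus_\tau M_\tau$. The
symbol $\eps$ always denotes a variable with $\eps^2=0$.

\section{Raynaud Schemes}

We recall the results of \cite{Ray}, \S 1. Assume first that $F$ is a
field, with residue field $\kappa$. A {\em Raynaud scheme} over a
$W$-algebra $R$ is a finite locally free scheme $H$ in $\kappa$-vector
spaces such that all eigenspaces of $\kappa^\times$ in the augmentation
ideal are invertible modules. Each $\tau\in\Sigma$ gives a character
$\chi_\tau:\kappa^\times\to W^\times$. A {\em trivialization} of $H$ is a
choice of generators $r_\tau$ of the corresponding eigenspaces. For
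general $F$ we take a product of such objects, one for each factor.

There is a constant $w\in pW^\times$ (one can arrange that it is the
same for all factors) such that trivialized Raynaud schemes correspond
to families $(a_\tau,b_\tau)_\tau$ in $R$ with $a_\tau b_\tau=w$. We have
$$ \cO_H=R[r_\tau;\ \tau\in\Sigma]/(r_{\tau^-}^p-a_\tau r_\tau),\qquad
   \omega_{H,\tau}=(R/a_\tau)\,dr_\tau . $$
If $F$ is a field, the eigenspaces of the augmentation ideal are
generated by the monomials $\prod r_\tau^{n_\tau}\neq1$ with
$0\le n_\tau<p$. Cartier duality interchanges $a_\tau$ and $b_\tau$.

Let $H'$ be a second trivialized Raynaud scheme. An $O_F$-linear
homomorphism $e:H\to H'$ is given by $e^*r'_\tau=e_\tau r_\tau$, where
\begin{equation}\label{binom}
 a'_\tau e_\tau=a_\tau e_{\tau^-}^p,\qquad
 b_\tau e_\tau=b'_\tau e_{\tau^-}^p .
\end{equation}
The dual homomorphism has the same parameters $e_\tau$.

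Now suppose that $b_\tau=a'_\tau=0$ in $R$ for some $\tau$. Since
$\Hom(H,\G_a)=\Lie H^\vee$, the function $r_\tau$ is then additive.
Moreover $(\Lie H')_\tau$ is free of rank one, with a basis
$\partial_\tau$ dual to $dr'_\tau$.

\begin{lem}\label{translate}
In this situation, let $\lambda\in R$. The homomorphism
$e+\eps\lambda r_\tau\partial_\tau:H\to H'$ over $R[\eps]$ has the
parameters
$$ e_\rho+\eps\lambda(\delta_{\rho\tau}+\gamma_\rho),\qquad
   \text{where } \gamma_\rho\in a_\rho e_{\rho^-}R . $$
\end{lem}

{\em Proof.} We may assume that $F$ is a field. Consider $\partial_\tau$
as an invariant derivation of $\cO_{H'}$. The pull-back of $r'_\rho$ is
$e_\rho r_\rho+\eps\lambda r_\tau\, e^*(\partial_\tau r'_\rho)$. The
element $\partial_\tau r'_\rho-\delta_{\rho\tau}$ lies in the
augmentation ideal and has the character $\chi_\rho\chi_\tau^{-1}$. So it
is a multiple of $(r'_\tau r'_{\sigma\tau}\cdots r'_{\rho^-})^{p-1}$, where
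for $\rho=\tau$ the product runs over all of $\Sigma$. The pull-back of
this monomial is a multiple of
$e_{\rho^-}(r_\tau\cdots r_{\rho^-})^{p-1}$, and
$r_\tau(r_\tau\cdots r_{\rho^-})^{p-1}=a_{\sigma\tau}\cdots a_\rho\, r_\rho$.
\qed

\section{Toroidal Schemes}\label{toroidal}

Let $O$ be a discrete valuation ring finite over $W$, and $\varpi$ a
uniformizer. Let $L$ be a lattice, written multiplicatively, and let
$t\in L$ be a primitive element. Let $P\subset L$ be a finitely
generated submonoid which generates $L$, contains $t$, and all of whose
elements divide a power of $t$. Put
$$ A(P)=O[P]/(t-\varpi). $$
This is a flat $O$-algebra whose generic fibre is a torus. Its
normalization is $A(P^{\rm sat})$, and we call $\Spec A(P^{\rm sat})$ an
affine {\em toric scheme}.

We endow $O$-schemes with the log structure given by the functions which
are invertible on the generic fibre. Toric schemes are log smooth over
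$O$. We use the following facts about $O$-schemes of finite type.

\begin{enumerate}
\item Log smooth schemes are flat, normal and Cohen-Macaulay \cite{K}.
The normalization of a product of log smooth schemes is log smooth, and
so is the normalization of a base change to a finite extension of $O$.
\item Log smoothness can be checked on a smooth covering. Indeed, a
smooth morphism of normal schemes identifies the Cartier divisors
supported in the special fibres of corresponding strictly henselian
local rings. So the log structure is fine and saturated if this holds on
the covering, the covering is strict, and one can apply \cite{O},
theorem 4.6.
\item A log regular scheme has a projective resolution of singularities
which is an isomorphism where the log structure is trivial (\cite{K},
\cite{N}). This applies in particular to log smooth schemes.
\item After a suitable finite extension of $O$, a log smooth scheme has
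a projective modification which is semi-stable and has the same generic
fibre (\cite{KKMS}, \cite{S}).
\end{enumerate}

\section{A Criterion for Smoothness}

\begin{lem}\label{criterion}
Let $U\to M$ be a morphism of flat $W$-schemes of finite type whose
generic fibres are equidimensional of dimensions $m+h$ and $m$. Assume
that $M$ is normal. If at $u\in U(k)$ the tangent space of the fibre has
dimension at most $h$, then the morphism is smooth at $u$.
\end{lem}

{\em Proof.} Let $\hat A$ be the completed local ring of $M$ at the
image of $u$. It is a normal domain of dimension $m+1$. The ring
$\hat\cO_{U,u}$ has dimension $m+h+1$ and is a quotient of the domain
$\hat A[[T_1,\dots,T_h]]$ of the same dimension. So the two are equal.
\qed

\chapter{Chains of Two Isogenies}

\section{Definition and Basic Properties}

\begin{Def}
Let $\cN$ be the $S$-scheme which parametrizes the $O_F$-stable finite
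locally free subgroups $H'\subset C\subset X[p^2]$ such that $H'$ and
$H=C/H'$ are Raynaud schemes.
\end{Def}

Since the ranks of the eigenspaces are locally constant, $\cN$ is
projective over $S$. Over $\cN$ we have a chain of isogenies
$$ X_0=X\stackrel{f'}{\lto}X_1=X/H'\stackrel{f}{\lto}X_2=X/C. $$
Let $g':X_1\to X_0$ be the isogeny with $g'f'=p$. It restricts to a
homomorphism $e:H\to H'$, namely the one induced by multiplication by
$p$ on $C$. The scheme $S_0(p^2)$ is the open and closed part of the
generic fibre of $\cN$ where $e$ is an isomorphism. We denote its
schematic closure by $Y$.

Let $\wt\cN\to\cN$ be the $\G_m^{2d}$-torsor of trivializations of $H$
and $H'$. For any $\cN$-scheme, a tilde denotes the pull-back of this
torsor. On $\wt\cN$ we have the functions
$a_\tau,b_\tau,a'_\tau,b'_\tau,e_\tau$.

For the rest of this chapter fix a point $z\in\wt Y(k)$. Let $\cD$ be the
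universal deformation ring of the chain at $z$ together with its
trivializations. By versality, $\hat\cO_{\wt\cN,z}$ is a power series ring
over $\cD$. We fix a retraction $\hat\cO_{\wt\cN,z}\to\cD$. Thus every
deformation of the trivialized chain gives a point of $\wt\cN$.

The ring $\cD$ is also the deformation ring of the dual chain
$X_2^\vee\to X_1^\vee\to X_0^\vee$. Passing to the dual chain replaces $C$
by $C^\vee$, preserves $e_\tau$, and interchanges
\begin{equation}\label{duality}
 a_\tau\longleftrightarrow b'_\tau,\qquad b_\tau\longleftrightarrow a'_\tau .
\end{equation}

Over $\cD$ we have the Hodge filtrations of the covariant Dieudonn\'e
crystals,
$$ 0\lto\cF_i=\omega_{X_i^\vee}\lto D_i\lto\ft_i=\Lie X_i\lto0 . $$

\begin{lem}\label{basic}
Let $\tau\in\Sigma$.

i) The rank $m_\tau$ of $\ft_{i,\tau}$ is independent of $i$. At $z$, the
maps $D_{0,\tau}\to D_{1,\tau}\to D_{2,\tau}$ have corank one.

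ii) Up to units, the determinants of $f$ on $\ft_{1,\tau}$ and on
$\cF_{1,\tau}$ are $a_\tau$ and $b_\tau$. The analogous statement holds
for $f'$.

iii) Let $\eta\in\omega_{X_0,\tau}$ be a lift of $dr'_\tau$. Then
$g'^*\eta=b'_\tau\ell_\tau$ for some $\ell_\tau\in\omega_{X_1,\tau}$ with the
following property: if $a'_\tau(z)=0$, then $\ell_\tau(z)$ is a non-zero
linear form on $\ft_{1,\tau}$ which vanishes on the image of
$\ft_{0,\tau}$.
\end{lem}

{\em Proof.} i) As $Y$ is flat, $z$ lifts to a complete discrete valuation
ring of mixed characteristic. There the isogenies induce isomorphisms on
the Lie algebras after inverting $p$. This proves the first claim. Let
$n_\tau$ be the length of the $\tau$-part of the cokernel of $f$ on the
Dieudonn\'e modules. Since the Lie algebra is the cokernel of the
Verschiebung, the equality of the ranks gives $n_\tau=n_{\sigma\tau}$. As
$H$ has rank $\#\kappa$ in each factor, all $n_\tau$ equal $1$. The same
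applies to $f'$.

ii) The cokernel of $f^*:\omega_{X_2}\to\omega_{X_1}$ is $\omega_H$, and the
cokernel of $\cF_1\to\cF_2$ is $\omega_{H^\vee}$.

iii) By i) and \cite{RZ}, chapter 3, the deformation ring of $f'$ is a
completed local ring of a product of standard local models. It is flat
over $W$ by \cite{G}. Over this ring, the relations $g'f'=p$ and
$a'_\tau b'_\tau=w$ together with ii) imply that on the $\tau$-parts
$g'^*=u\,b'_\tau\adj(f'^*)$ for a unit $u$. This identity pulls back to
$\cD$. Put $\ell_\tau=u\adj(f'^*)\eta$. If $a'_\tau(z)=0$, then $f'^*$ has
corank one at $z$, and $\eta$ generates its cokernel. Hence
$\ell_\tau(z)\ne0$ and $f'^*\ell_\tau(z)=0$. \qed

\begin{stz}\label{relation}
There are functions $x_\tau,y_\tau$ in a neighbourhood of $z$ in $\wt\cN$
such that
\begin{equation}\label{linear}
 e_\tau=b'_\tau x_\tau+a_\tau y_\tau .
\end{equation}
\end{stz}

{\em Proof.} As $e$ is the restriction of $g'$, the image of
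$g'^*\eta=b'_\tau\ell_\tau$ in $\omega_{H,\tau}=(\cD/a_\tau)\,dr_\tau$ is
$e_\tau\,dr_\tau$. So $e_\tau\in(a_\tau,b'_\tau)$ holds in $\cD$, hence in
$\hat\cO_{\wt\cN,z}$, and hence in $\cO_{\wt\cN,z}$. \qed

We fix such functions. The duality (\ref{duality}) interchanges the roles
of $x_\tau$ and $y_\tau$.

\section{The Tangent Space}

Let $T$ be the space of tangent vectors to the special fibre of $\wt\cN$
at $z$ on which all $da_\tau,db_\tau,da'_\tau,db'_\tau$ vanish. Put
$$ J=\{\tau;\ b_\tau(z)=a'_\tau(z)=0\},\qquad
   J_0=\{\tau\in J;\ a_\tau(z)=b'_\tau(z)=0\}. $$

\begin{stz}\label{tangent}
i) We have $\dim T=N+\#J$.

ii) Let $\rho\in J_0$. There is a deformation over $k[s]/s^2$ with
$a_\rho=s$, in which all the other functions
$a_\tau,b_\tau,a'_\tau,b'_\tau$ are constant. The same holds with
$b'_\rho$ in place of $a_\rho$.
\end{stz}

{\em Proof.} By Grothendieck--Messing theory \cite{Me}, a deformation of
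the chain over $k[\eps]$ is given by $O_F$-linear maps
$u_i:\cF_i\to\ft_i$ over $k$ with $u_1f'=f'u_0$ and $u_2f=fu_1$. These
conditions decompose according to $\Sigma$. We fix $\tau$, drop it from
the notation, and put $h=m(n-m)$.

Let $V$ be the space of pairs $(u_1,u_2)$ with $u_2f=fu_1$, for which
those of the functions $a,b$ that vanish at $z$ remain zero. We claim that
the image of $V$ in $\Hom(\cF_1,\ft_1)$ is
$$ \bar V=\{u_1;\ u_1 \text{ vanishes on } \ker(f|\cF_1)\}, $$
and that $\dim V=h-1$ if $a(z)=b(z)=0$, and $\dim V=h$ otherwise.

If $b(z)\neq0$, then $f|\cF_1$ is bijective, $u_1$ is arbitrary and
determines $u_2$, and $a=w/b$ remains zero. If $a(z)\ne0$, then
$f|\ft_1$ is bijective, $u_2$ is arbitrary and determines $u_1$, and $b$
remains zero. The claim follows in both cases.

Now let $a(z)=b(z)=0$. By lemma \ref{basic}, the kernel of
$f:D_1\to D_2$ is spanned by a vector $\mu\in\cF_1$, and the image
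contains $\cF_2$. Choose $\nu\in D_1$ with
$\cF_2=f(\cF_1)\oplus kf(\nu)$. Its class $\bar\nu$ spans
$\ker(f|\ft_1)$. The equation $u_2f=fu_1$ says that
$u_1(\mu)=\beta\bar\nu$ for some $\beta\in k$, and determines $u_2$ on
$f(\cF_1)$. The vector $u_2(f\nu)\in\ft_2$ is arbitrary. In the deformation
we have $f(\mu+\eps\beta\nu)=\eps\beta f(\nu)$, and $f(\nu)$ is congruent
to $-\eps u_2(f\nu)$ modulo the deformed $\cF_2$. So, up to non-zero
factors, $db$ is $\beta$ and $da$ is the class of $u_2(f\nu)$ in
$\coker(f|\ft_1)$. Hence $V$ has the image $\bar V$, and its dimension is
$(h-m)+(m-1)$. This proves the claim.

Dually, the corresponding space $V'$ of pairs $(u_0,u_1)$ has the image
$$ \bar V'=\{u_1;\ \im u_1\subseteq f'(\ft_0)\}, $$
and its dimension is $h-1$ if $a'(z)=b'(z)=0$, and $h$ otherwise. The
quotient of $\Hom(\cF_1,\ft_1)$ by $\bar V+\bar V'$ is
$\Hom(\ker(f|\cF_1),\coker(f'|\ft_0))$. It has dimension $1$ if
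$\tau\in J$, and is zero otherwise.

It remains to take the trivializations into account. Replacing $r_\tau$ by
$(1+\eps c)r_\tau$ multiplies $a_\tau$ by $1-\eps c$ and $b_\tau$ by
$1+\eps c$, and does not change the other $a_\rho,b_\rho$. So if
$a_\tau(z)=b_\tau(z)=0$, then $c$ is arbitrary. Otherwise there is exactly
one choice which makes $a_\tau$ and $b_\tau$ constant. The same holds for
$H'$. Thus $\tau$ contributes $h+1$ to $\dim T$ if $\tau\in J$, and $h$
otherwise. The relative dimension of $\hat\cO_{\wt\cN,z}$ over $\cD$ is
$N-\sum_\tau m_\tau(n-m_\tau)$, and i) follows.

For ii), take $u_0=u_1=0$, and take $u_2$ concentrated in the component
$\rho$, zero on $f(\cF_1)$, with $u_2(f\nu)\notin f(\ft_1)$. Then adjust
the trivializations. The second statement is dual to the first. \qed

\section{The Differential of the Linear Relation}

\begin{stz}\label{vectors}
For each $\tau\in J$ there are $v_\tau,v'_\tau\in T$ with the following
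properties.

i) For all $\rho\in J$ we have
$de_\rho(v_\tau)=\delta_{\rho\tau}b'_\tau(z)$ and
$de_\rho(v'_\tau)=\delta_{\rho\tau}a_\tau(z)$.

ii) For all $\rho\in J_0$ we have
$$ dx_\rho(v_\tau)=dy_\rho(v'_\tau)=\delta_{\rho\tau},\qquad
   dy_\rho(v_\tau)=dx_\rho(v'_\tau)=0. $$
\end{stz}

{\em Proof.} By duality it suffices to construct $v_\tau$. Let $R=k$ or
$R=k[s]/s^2$, and consider a deformation of $z$ over $R$ in which
$b_\tau=a'_\tau=0$. By lemma \ref{basic} iii) there is
$\xi\in\ft_{1,\tau}\otimes R$ with $\ell_\tau(\xi)=1$. We fix $\xi$ for
$R=k$, and use lifts of this vector for $R=k[s]/s^2$.

We define a deformation over $R[\eps]$. The isogeny $f':X_0\to X_1$ and
the trivialized Raynaud schemes $H$, $H'$ are obtained by base change from
$R$. The embedding $\iota:H\to X_1$ is replaced by
$$ \iota+\eps\,r_\tau\,\xi . $$
This is an $O_F$-linear homomorphism because $r_\tau$ is additive. It is a
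closed immersion, and we let $X_2$ be its cokernel. For $R=k$ we obtain a
vector $v_\tau\in T$.

By lemma \ref{basic} iii) we have $g'_*\xi=b'_\tau\partial_\tau$. So $e$ is
replaced by $e+\eps b'_\tau r_\tau\partial_\tau$. Denote by a dot the
coefficient of $\eps$. Lemma \ref{translate} gives
\begin{equation}\label{dot}
 \dot e_\rho=\delta_{\rho\tau}\,b'_\tau\qquad
 \text{whenever } a_\rho e_{\rho^-}=0 \text{ in } R .
\end{equation}
If $a'_\rho=0$ in $R$, then $a_\rho e_{\rho^-}^p=0$ by (\ref{binom}). For
$R=k$ and $\rho\in J$ this implies $a_\rho e_{\rho^-}=0$, and i) follows.

Now let $\rho\in J_0$, and start with one of the two deformations of
proposition \ref{tangent} ii). Then $(a_\rho,b'_\rho)$ is $(s,0)$ or
$(0,s)$. In the first case $se_{\rho^-}^p=0$, so $e_{\rho^-}\in sR$. Hence
$a_\rho e_{\rho^-}=0$ in both cases. From (\ref{linear}) and (\ref{dot})
we obtain
$$ b'_\rho\,\dot x_\rho+a_\rho\,\dot y_\rho=\delta_{\rho\tau}\,b'_\rho
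   \qquad\text{in } k[s]/s^2 . $$
Modulo $s$, the elements $\dot x_\rho$ and $\dot y_\rho$ are
$dx_\rho(v_\tau)$ and $dy_\rho(v_\tau)$. So the first deformation yields
$dy_\rho(v_\tau)=0$, and the second one yields
$dx_\rho(v_\tau)=\delta_{\rho\tau}$. \qed

\chapter{The Local Model}

\section{Definition of the Local Model}

Let $L$ be the lattice with basis $t,a_\tau,e_\tau$ $(\tau\in\Sigma)$.
Following (\ref{binom}), we define elements of $L$ by
$$ b_\tau=t/a_\tau,\qquad a'_\tau=a_\tau e_{\tau^-}^p/e_\tau,\qquad
   b'_\tau=t/a'_\tau . $$
For a family $c=(c_\tau)_\tau$ with $c_\tau\in\{a_\tau,b'_\tau\}$, let
$P_c\subset L$ be the monoid generated by all
$$ a_\tau,\quad b_\tau,\quad a'_\tau,\quad b'_\tau,\quad
   a_\tau/c_\tau,\quad b'_\tau/c_\tau,\quad e_\tau/c_\tau . $$
After inverting $t$, the elements $e_{\tau^-}^p/e_\tau$ become units.
Hence so does a positive power of each $e_\tau$. So every element of $P_c$
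divides a power of $t$, and we have the rings $A(P_c)=W[P_c]/(t-w)$ of
section \ref{toroidal}.

The cones dual to the $P_c$ meet along common faces. They are obtained by
cutting the set of homomorphisms $\nu:L\to{\mathbb R}$ with
$$ 0\le\nu(a_\tau),\ \nu(a'_\tau)\le\nu(t),\qquad
   \nu(e_\tau)\ge\min\big(\nu(a_\tau),\nu(b'_\tau)\big) $$
along the hyperplanes $\nu(a_\tau)=\nu(b'_\tau)$.

\begin{Def}
i) The local model $\Mloc$ is the toric scheme obtained by glueing the
schemes $\Spec A(P_c^{\rm sat})$.

ii) The scheme $Y_0$ is the normalization of the blow-up of $Y$ in the
product of the ideals $(a_\tau,b'_\tau)$.
\end{Def}

These ideals do not depend on the trivializations, and they contain $p$.
So $Y_0$ is a model of $S_0(p^2)$. By (\ref{binom}), the functions
$a_\tau,e_\tau$ define a morphism from the generic fibre of $\wt Y_0$ to that
of $\Mloc$, under which all the elements of $L$ named above pull back to
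the functions with the same names.

\section{The Local Model Diagram}

\begin{thm}\label{diagram}
This morphism extends to a morphism $\wt Y_0\to\Mloc$ which is smooth
along the special fibre. In particular, $Y_0$ is log smooth over $W$.
\end{thm}

{\em Proof.} Let $U$ be the chart of the blow-up of $\wt Y$ on which
$c_\tau$ generates $(a_\tau,b'_\tau)$ for all $\tau$. Put
$\alpha_\tau=a_\tau/c_\tau$ and $\beta_\tau=b'_\tau/c_\tau$. As $U$ is flat
over $W$, proposition \ref{relation} gives, locally on $U$,
\begin{equation}\label{divided}
 e_\tau/c_\tau=\beta_\tau x_\tau+\alpha_\tau y_\tau .
\end{equation}
So we have a morphism $U\to\Spec A(P_c)$. Let $U'$ be the closure of the
generic fibre in $U\otimes_{A(P_c)}A(P_c^{\rm sat})$. It is finite over
$U$ and has the same generic fibre, which has dimension $N+2d$.

Let $u\in U'(k)$, with image $z\in\wt Y(k)$. Consider a tangent vector at
$u$ to the fibre of $U'\to\Spec A(P_c^{\rm sat})$. It is determined by its
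image in $\wt\cN$, since $\cO_{U'}$ is generated over $\cO_{\wt\cN}$ by
$P_c^{\rm sat}$. This image lies in $T$, and by (\ref{divided}) it is
annihilated by the linear forms
$$ \varphi_\rho=\beta_\rho(u)\,dx_\rho+\alpha_\rho(u)\,dy_\rho,\qquad
   \rho\in J . $$
We claim that for $\rho,\tau\in J$
$$ \varphi_\rho(v_\tau)=\delta_{\rho\tau}\,\beta_\tau(u),\qquad
   \varphi_\rho(v'_\tau)=\delta_{\rho\tau}\,\alpha_\tau(u). $$
For $\rho\in J_0$ this is proposition \ref{vectors} ii). For
$\rho\in J\setminus J_0$ we have $c_\rho(z)\neq0$, so
$\varphi_\rho=c_\rho(z)^{-1}de_\rho$ on $T$, and we apply part i) of that
proposition.

One of $\alpha_\tau,\beta_\tau$ equals $1$. Hence the $\varphi_\rho$ are
linearly independent on $T$. By proposition \ref{tangent}, the tangent
space of the fibre has dimension at most $N$. Lemma \ref{criterion} shows
that $U'\to\Spec A(P_c^{\rm sat})$ is smooth at $u$.

It follows that $U'$ is normal, so it is the part of $\wt Y_0$ over $U$.
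The morphisms $U'\to\Mloc$ glue because they agree on the generic fibre.
The last assertion follows from fact 2 of section \ref{toroidal}. \qed

The morphism is smooth on the generic fibre as well. Indeed, it is
equivariant for $\G_m^{2d}$, which acts transitively on the generic fibre
of $\Mloc$. This proves part i) of the main theorem.

\section{The Equations for $F=\Q_p$}

In this section and the next two we assume that $F=\Q_p$, and drop the
index $\tau$. On $\wt Y$ the function $e$ is not a zero divisor, so
$$ a'=ae^{p-1},\qquad b=b'e^{p-1},\qquad w=ab'e^{p-1}. $$
Consider the regular schemes
\begin{align*}
 M_1&=\Spec W[a,b',e]/(ab'e^{p-1}-w),\\
 M_2&=\Spec W[a,b',x,y]/(ab'(b'x+ay)^{p-1}-w).
\end{align*}

\begin{thm}\label{regular}
The scheme $Y$ is regular. More precisely, let $z\in\wt Y(k)$.

i) If $a(z)\ne0$ or $b'(z)\neq0$, then $(a,b',e):\wt Y\to M_1$ is smooth
at $z$.

ii) If $a(z)=b'(z)=0$, and if $x,y$ are any functions on $\wt Y$ near $z$
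with $e=b'x+ay$, then $(a,b',x,y)$ defines a morphism to $M_2$ which is
smooth at $z$.
\end{thm}

{\em Proof.} We use lemma \ref{criterion}. In case i), the tangent space
of the fibre is contained in the kernel of $de$ on $T$. By propositions
\ref{tangent} and \ref{vectors} i), this has dimension at most $N$.

In case ii) we have $J_0\neq\emptyset$, so $\dim T=N+1$. For the functions
$x,y$ of proposition \ref{relation}, the forms $dx,dy$ are independent on
$T$ by proposition \ref{vectors} ii). So the tangent space of the fibre
has dimension at most $N-1$, as required. In particular $a,b'$ is a
regular sequence at $z$. Any other choice of $(x,y)$ therefore differs
from this one by a multiple of $(a,-b')$, which does not change the
fibre. \qed

\section{The Covering of Level $\Gamma_1(p^2)$}

Denote by $I$ and $I^*$ the first Fitting ideals of $\omega_C$ and
$\omega_{C^\vee}$ on $Y$. They define the loci where these modules need
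two generators.

\begin{lem}\label{equation}
Let $z\in\wt Y(k)$.

i) Near $z$ we have $I=(a,x)$ and $I^*=(b',y)$, for any $x,y$ with
$e=b'x+ay$.

ii) If $a(z)=0$, then $x$ and $y$ can be chosen such that near $z$ the
covering $S_1(p^2)\to S_0(p^2)$ is given by
$$ r^{p-1}=a,\qquad \Phi(v)=x/a . $$
Here $\Phi$ is a polynomial of degree $p$ over $\cO_{\wt Y,z}$ with
$\Phi(0)=0$, whose leading coefficient lies in $W^\times$.
\end{lem}

{\em Proof.} Assume that $a(z)=0$, and work over the local ring at $z$.
The group $\mu_{p-1}(\Z_p)$ acts on $C$. Lift $r'\in\cO_{H'}$ to an
eigenfunction $q\in\cO_C$. As $\cO_H$ is local, $1,q,\dots,q^{p-1}$ is a
basis of $\cO_C$ over $\cO_H$. Comparing characters and restricting to
$H'$, we find
$$ q^p=a'q+\phi\,r+\sum_{i=1}^{p-1}\phi_i\,r^{p-i}q^i $$
with $\phi,\phi_i\in\cO_{\wt Y,z}$. So $\omega_C$ is generated by $dr,dq$
with the relations $a\,dr=0$ and $a'dq+\phi\,dr=0$. As $a$ divides $a'$,
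we get $I=(a,\phi)$. As $a'$ is not a zero divisor, $\omega_H\to\omega_C$ is
injective.

Over the completed local ring, lift $dq$ to $\eta\in\omega_{X_0}$. There
is $\ell\in\omega_{X_1}$ with $f'^*\ell=a'\eta$, and then
$g'^*\eta=(p/w)\,b'\ell$. The image of $\ell$ in $\omega_C$ is
$a'dq=-\phi\,dr$, so its image in $\omega_H$ is $-\phi\,dr$. The image of
$g'^*\eta$ in $\omega_H$ is $e\,dr$. Hence
$$ e\equiv-(p/w)\,b'\phi \pmod a, $$
and we can take $x=-(p/w)\phi$.

On the generic fibre, the generators of $C$ are the points with $r\neq0$,
i.e.\ with $r^{p-1}=a$. Put $v=q/r$, and divide the equation for $q$ by
$r^p=ar$. This gives
$$ v^p-e^{p-1}v-\sum_{i=1}^{p-1}\phi_i v^i=\phi/a, $$
which proves ii).

By theorem \ref{regular}, $b'$ is not a zero divisor modulo $a$. So the
ideal $(a,x)$ is independent of the choice of $x$, and it equals $I$. If
$a(z)\neq0$, then $\omega_C=\omega_{H'}$ is cyclic and both ideals are
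trivial. The statement about $I^*$ is dual. \qed

Where $a$ is invertible, $H$ is \'etale. There we denote by
$C^\times\subset C$ the inverse image of the complement of the zero
section of $H$. It is finite and flat over $\wt Y$, and its generic fibre
is the covering in question.

\begin{lem}\label{etalecase}
The morphism $C^\times\to M_1$ is smooth along the special fibre.
\end{lem}

{\em Proof.} Let $\gamma\in C^\times(k)$ lie over $z$. If $a'(z)\neq0$,
then $C$ is \'etale and we apply theorem \ref{regular} i).

Otherwise $e(z)=0$ and $J\neq\emptyset$. The kernel $T'$ of $de$ on $T$ has
dimension $N$, and the fibre of $C^\times$ over $z$ has a one-dimensional
tangent space at $\gamma$. By lemma \ref{criterion}, it suffices to find a
deformation in $T'$ over which $\gamma$ does not lift to a point of $C$.

If $b'(z)=0$, the vector $v_\tau$ constructed in proposition \ref{vectors}
lies in $T'$. In this deformation $f'$ is constant, and the point of $H$
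below $\gamma$ is moved by a non-zero multiple of $\eps\xi$. Since
$\ell_\tau(\xi)=1$, the vector $\xi$ is not in the image of $\ft_0$. So
$\gamma$ does not lift.

If $b'(z)\neq0$, then $C\cong\mu_p\times\Z/p\Z$ at $z$. This is the
$p$-torsion of a direct factor $\mu_{p^\infty}\times\Q_p/\Z_p$ of $X_0$.
Deform this factor with Serre--Tate parameter $1+\eps$, and let $C$ be its
$p$-torsion. Then $H$ and $H'$ are constant and $e=0$, but $\gamma$ does
not lift. \qed

\begin{thm}\label{regular1}
For $F=\Q_p$, the scheme $S_1(p^2)$ has a regular model over $W$.
\end{thm}

{\em Proof.} Let $B'$ be the blow-up of $Y$ in $I$, and let $Z$ be its
normalization in $S_1(p^2)$. Where $a$ is invertible, $Z$ is regular by
lemma \ref{etalecase}. By fact 3 of section \ref{toroidal}, it suffices to
show that $Z$ is log regular for the divisor $a=0$.

We work near a closed point of $Y$ where $a=0$, and choose a local section
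of $\wt Y\to Y$. By theorem \ref{regular}, $a$ is a regular parameter, and
either $x$ is a unit or $a,x$ is part of a regular system of parameters.
So $B'$ is regular, and the divisor of $a$ on $B'$ has normal crossings.
We first adjoin $v$, near a closed point of $B'$.

If $\theta=x/a$ is regular at this point, we obtain the hypersurface
$\Phi(v)=\theta$. On the fibre of $B'\to Y$ the function $\theta$ is a
coordinate, while $a$ and the coefficients of $\Phi$ are constant. So the
hypersurface is regular, and $a$ is a regular parameter on it.

Otherwise $\alpha=a/x$ vanishes at the point and is a regular parameter.
Then $u=1/v$ satisfies
\begin{equation}\label{kummer}
 u^p=\alpha\,\Psi(u),\qquad\text{where } \Psi(u)=u^p\,\Phi(1/u).
\end{equation}
Here $\deg\Psi<p$ and $\Psi(0)\in W^\times$. So (\ref{kummer}) defines a
finite covering which is regular, with $u$ in place of $\alpha$ as a
parameter. On it, $a$ is a unit times $u^px$.

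In both cases we obtain a regular scheme on which the divisor of $a$ has
normal crossings. The scheme $Z$ is its normalization in the tame covering
$r^{p-1}=a$, and is therefore log regular. \qed

\section{The Log Smooth Model of Level $\Gamma_1(p^2)$}

Let $O=W[\zeta_{p^2}]$. Let $B$ be the blow-up of $Y$ in the product of the
three ideals
$$ I,\qquad I^*,\qquad b'I+aI^* . $$
Let $Y_1$ be the normalization of $B\otimes_WO$ in $S_1(p^2)\otimes_WO$.

\begin{thm}\label{logsmooth1}
For $F=\Q_p$, the scheme $Y_1$ is log smooth over $O$.
\end{thm}

{\em Proof.} Over $O[1/p]$, the generators of $C$ correspond bijectively to
those of $C^\vee$, by requiring that the pairing have the value
$\zeta_{p^2}$. So the whole situation is invariant under the duality
(\ref{duality}). Fix a point of $\wt B(k)$, with image $z\in\wt Y(k)$. At
this point one of the invertible ideals $b'I$, $aI^*$ contains the other.
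By duality it suffices to treat the two cases below. In each of them we
show that near this point the normalization of $\wt B$ in the covering
$S_1(p^2)$ is smooth over a toric scheme over $W$. The theorem then follows
from facts 1 and 2 of section \ref{toroidal}.

{\em First case: $a(z)\neq0$.} The three ideals are $(1)$, $(b',e)$ and
$(b',e)$. They come from monomial ideals on $M_1$, and the assertion
follows from lemma \ref{etalecase}.

{\em Second case: $a(z)=b'(z)=0$, and $b'I\subseteq aI^*$ at our point.}
Choose $x,y$ as in lemma \ref{equation} ii). By theorem \ref{regular} ii),
near our point $\wt B$ is the pull-back of the corresponding blow-up $B_2$
of $M_2$, and it is smooth over $B_2$.

Let $j=a$ if $a$ generates $I$ at our point, and $j=x$ otherwise. Then
$b'I+aI^*=(b'j,e)$. Let $c\in\{b'j,e\}$ be a generator of this ideal. By
assumption, $I^*=(c/a)$. In the lattice with basis $a,b',e,x$, let $P$ be
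the monoid generated by
$$ j,\quad b',\quad a/j,\quad x/j,\quad c/a,\quad e/c,\quad b'j/c, $$
and put $t=ab'e^{p-1}$. The ring $A=W[P]/(t-w)$ is contained in the local
ring of $B_2$ at our point. It contains the elements
$$ ay/c=e/c-(b'j/c)(x/j),\qquad ab'/c=(b'j/c)(a/j), $$
and hence it contains $y$. One of these two elements is a unit at our
point, since $aI^*=(c)$. So the three ideals are invertible in the
corresponding local ring of $A$. By the universal property of the blow-up,
this local ring coincides with that of $B_2$. Thus $\wt B$ is smooth over
$\Spec A$ near our point. We now adjoin $v$.

Suppose that $j=a$. Then $A=A(P')[\theta]$, where $\theta=x/a$ and $P'$ is a
monoid in the lattice with basis $a,b',e$. We have $x=a\theta$ and
$y=e/a-b'\theta$, and $a,b'$ vanish at our point. So the tangent vector
$\partial/\partial\theta$ maps to zero in $M_2$. It therefore lifts to a
tangent vector of $\wt B$ which maps to zero in $\wt Y$, and this vector
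annihilates the coefficients of $\Phi$. By the Jacobian criterion, the
finite covering $\Phi(v)=\theta$ of $\wt B$ is smooth over $\Spec A(P')$.

Suppose that $j=x$. Then $\alpha=a/x$ vanishes at our point, and the
covering is given by (\ref{kummer}). For $\mu\in P$ let $n(\mu)$ be the
exponent of $\alpha$ in $\mu$ with respect to the basis $a,b',e,\alpha$. As
$n(t)=0$, the rule $\mu\mapsto\mu\,\Psi(u)^{n(\mu)}$ defines, near $u=0$, a
morphism over the $u$-line
$$ \wt B\times\A^1\lto\Spec A\times\A^1 . $$
For $u=0$ it is the given smooth morphism, followed by an automorphism of
$\Spec A$. So it is smooth at our point, by the fibrewise criterion. The
covering (\ref{kummer}) is the inverse image of the subscheme
$u^p=\alpha$. Hence it is smooth over $\Spec A(P')$, where now $P'$ is the
monoid generated by $P$ and $u$ in the lattice with basis $a,b',e,u$.

In either situation it remains to adjoin $r$ and to normalize. This
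amounts to replacing the basis element $a$ by $r=a^{1/(p-1)}$ and
saturating the monoid. The element $t$ remains primitive, since $b'$ occurs
in it with exponent one. As normalization commutes with smooth base change,
the result is smooth over a toric scheme. \qed

\section{Proof of the Main Theorem}

Part i) has been proved above. For ii), write $X=\prod_{i=1}^dX^{(i)}$
according to the factors of $F$. Each $X^{(i)}$ is versal. Let
$Y_1^{(i)}\to S\otimes O$ be the model given by theorem \ref{logsmooth1}.
We claim that the normalization of the fibre product of the $Y_1^{(i)}$
over $S\otimes O$ is log smooth.

Over the $d$-fold product $S^d$ we have the versal $p$-divisible group
$X'=\prod_i{\rm pr}_i^*X^{(i)}$. Let $U\to S\times S^d$ be the scheme of
$O_F$-linear isomorphisms $X[p^2]\cong X'[p^2]$. Truncation of
$p$-divisible groups is formally smooth (\cite{I}, th\'eor\`eme 4.4). So
along its special fibre, $U$ is smooth over $S$ and over $S^d$. It is
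surjective over $S$. The construction of $Y_1^{(i)}$ depends only on
$X^{(i)}[p^2]$ and commutes with smooth base change. Hence the fibre product
of the $Y_1^{(i)}$ over $S\otimes O$ has a smooth covering which, along the
special fibre, is smooth over their product over $O$. The claim follows
from facts 1 and 2 of section \ref{toroidal}.

Part iii) follows from i), ii) and fact 4. Part iv) follows from i), fact 3
and theorem \ref{regular1}. \qed

\medskip
{\bf Remark.} The models $Y_0$ and $Y_1$ involve no choices. If $S$ and $X$
are defined over the ring of integers of an unramified $p$-adic field, as
is the case for Shimura varieties, then $Y_0$ is defined over this ring,
and $Y_1$ is defined over its extension by $\zeta_{p^2}$. Both models are
compatible with the Hecke correspondences away from $p$.

\end{document}
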